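\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\LL}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\RR}{\mathcal R}
\newcommand{\TT}{\mathcal T}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\cont}{cont}

\title[Non-reciprocal numbers of small measure]{On the number and location of non-reciprocal algebraic numbers of small measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The dilatations of short geodesics in moduli space are roots of specializations of finitely many polynomials in several variables, and their number grows polynomially in the genus. We show that the same is true, with no geometric hypothesis, of all non-reciprocal algebraic numbers of bounded Mahler measure, with degree in place of genus. We deduce the non-reciprocal case of Boyd's conjecture that the set of Mahler measures is closed. Both results come from a finiteness theorem for rational functions over $\Q$ of bounded measure and arbitrary degree.
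\end{abstract}

\maketitle

\section{Introduction}

The \emph{Mahler measure} of a nonzero Laurent polynomial $R$ in $d$ variables is
\[ M(R)=\exp\int_{[0,1]^d}\log\left|R(e^{2\pi i t_1},\dots,e^{2\pi i t_d})\right|dt. \]
The measure $M(\alpha)$ of a nonzero algebraic number $\alpha$ is that of its minimal polynomial over $\Z$. We call $\alpha$ \emph{non-reciprocal} if $1/\alpha$ is not a Galois conjugate of $\alpha$. For $B\geq 1$ we set
\[ \A_n(B)=\{\text{non-reciprocal } \alpha \mid \deg\alpha\leq n,\ M(\alpha)\leq B\}. \]

Each $\A_n(B)$ is finite. Smyth \cite{Sm1} proved that it is empty when $B$ is less than $1.3247\ldots$, the real root of $x^3-x-1$. Pisot numbers of degree at least three are non-reciprocal and equal to their own measures, and Salem \cite{Sa} proved that the Pisot numbers form a closed set. Boyd \cite{Bo} conjectured that the set of measures of all integer polynomials, in any number of variables, is also closed. He observed that this would settle Lehmer's problem.

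Write $R^*(x_1,\dots,x_d)=R(x_1^{-1},\dots,x_d^{-1})$. We say that a nonzero integer Laurent polynomial $R$ is \emph{totally non-reciprocal} if $R$ and $R^*$ are coprime in $\Q[x_1^{\pm1},\dots,x_d^{\pm1}]$. The minimal polynomial of a non-reciprocal number is an example. Let $\LL$ be the set of measures of all totally non-reciprocal polynomials, and let $\LL_1\subset\LL$ be the set of measures of those in one variable.

Our first theorem locates these measures on the real line. It is the non-reciprocal case of Boyd's conjecture.

\begin{theorem}\label{T:location}
The set $\LL$ is closed, and it is the closure of $\LL_1$. Moreover, for each $B$, some finite derived set of $\LL\cap[1,B]$ is empty.
\end{theorem}

The next two theorems say that $|\A_n(B)|$ lies between two polynomials in $n$ whose degrees grow like powers of $B$. Throughout, $c$ denotes an absolute constant.

\begin{theorem}\label{T:count}
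Given $B\geq1$, there is a polynomial $P_B(n)$ of degree at most $cB^{12}$ so that
\[ |\A_n(B)|\leq P_B(n) \]
for all $n\geq1$.
\end{theorem}

\begin{theorem}\label{T:count2}
Given $d\geq1$, we have
\[ |\A_n(2d+2)|\geq\binom{\lfloor n/2\rfloor}{d} \]
for all $n\geq1$. This remains true if we count only algebraic integers whose conjugates have modulus at most $e^{L/n}$, where $L=2\log(3d+2)$.
\end{theorem}

Theorem~\ref{T:count2} is elementary, and polynomial lower bounds of this kind were given by Dubickas and Konyagin \cite{DK}. We include it to show that the degree in Theorem~\ref{T:count} must grow. For fixed $B$, the upper bound of \cite{DK}, which also counts reciprocal numbers, is exponential in $n$. We know of no earlier polynomial upper bound for general $B$, even for Pisot numbers.

\bigskip

\noindent{\bf Short geodesics and small measure.} A closed Teichm\"uller geodesic in the moduli space $\M_g$ has length $\log\lambda$, where $\lambda$ is the dilatation of a pseudo-Anosov homeomorphism. Leininger and Margalit \cite{LM} call the geodesic \emph{$L$-short} if $\log\lambda\leq L/g$, and they prove that the number of $L$-short geodesics is bounded by a polynomial in $g$. Their proof rests on the theorem of Farb, Leininger, and Margalit \cite{FLM} that the corresponding mapping tori, with the singular orbits removed, form a finite set. By McMullen's theory of the Teichm\"uller polynomial \cite{Mc}, the dilatations are then roots of polynomials $F(x^{a_1},\dots,x^{a_d})$, with $F$ drawn from a finite list.

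For $g\geq2$, a dilatation is an algebraic integer of degree at most $6g-6$ that is at least as large as the modulus of each of its conjugates \cite{Th,Fr}. So an $L$-short geodesic has $M(\lambda)\leq e^{6L}$, and one can ask whether this inequality alone explains the finite list and the polynomial bound on lengths. Our results show that it does when $\lambda$ is non-reciprocal. Non-reciprocal dilatations include all those of odd degree. For orientable foliations they are exactly those of the maps with vanishing Sah--Arnoux--Fathi invariant \cite{DS}.

The results also reach geodesics that are not short. For example, by Theorem~\ref{T:count}, the closed geodesics in $\M_g$ of length at most $\log B$ with Pisot dilatation have only polynomially many different lengths. The Arnoux--Yoccoz geodesics \cite{AY}, whose lengths tend to $\log2$, are of this kind.

\bigskip

\noindent{\bf Small measure and polynomials in several variables.} Theorems~\ref{T:location} and~\ref{T:count} follow from an arithmetic counterpart of the finiteness theorem of \cite{FLM}, which is the main result of this paper. For nonzero $P,Q\in\Z[x]$, define
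\[ M(P,Q)=\exp\int_0^1\log\max\left\{|P(e^{2\pi it})|,|Q(e^{2\pi it})|\right\}dt. \]
For a Laurent polynomial $F$ in $d$ variables and $a\in\Z^d$, the \emph{specialization} $F_a$ is $F(x^{a_1},\dots,x^{a_d})$. The \emph{length} of $F$ is the sum of the absolute values of its coefficients.

\begin{theorem}\label{T:universal}
Given $B\geq1$, there is an integer $d\leq cB^{12}$ and a finite set $\TT(B)$ of pairs of integer Laurent polynomials in $d$ variables, each of length at most $\exp(cB^{25})$, with the following property. If $P,Q\in\Z[x]$ are nonzero, have degree at most $n$, and satisfy $M(P,Q)\leq B$, then
\[ P/Q=F_a/G_a \]
for some $(F,G)\in\TT(B)$ and some $a\in\Z^d$ with $0\leq a_i\leq 2dn$.
\end{theorem}

Taking $Q=x^nP^*$, we will see that every non-reciprocal $\alpha$ is a root of a nonzero integer polynomial of length at most $\exp(cM(\alpha)^{25})$, whatever the degree of $\alpha$. Conversely, a root of an integer polynomial of length $\ell$ has measure at most $\ell$.

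We can also recover the minimal polynomials themselves. Call a Laurent polynomial \emph{cyclotomic} if it is $\pm x^k$ times a product of cyclotomic polynomials.

\begin{theorem}\label{T:minimal}
Given $B\geq1$, there is a finite set $\RR(B)$ of integer Laurent polynomials with the following property. If $P\in\Z[x]$ is totally non-reciprocal and $M(P)\leq B$, then $R_a=PE$ for some $R\in\RR(B)$, some integer vector $a$, and some cyclotomic $E$.
\end{theorem}

In particular, the Pisot numbers in any bounded interval fall into finitely many explicit families. The classical model for such a statement is Amara's list of the limit points of Pisot numbers below $2$ \cite{Am}.

\bigskip

\noindent{\bf Earlier ideas, and the reciprocal case.} Writing $P/P^*$ as a quotient of bounded analytic functions is the method of Salem \cite{Sa} and Smyth \cite{Sm1}. Finding a linear recurrence by the pigeonhole principle goes back to Thue and Pisot \cite{Pi}. Cantor \cite{Ca} proved that an integer power series that is a quotient of bounded analytic functions is rational, and Theorem~\ref{T:universal} can be read as a uniform version of his theorem. The new step is to look for a recurrence supported on a small set that is adapted to the function. We find the set by an increment argument, of a type that is standard in additive combinatorics, and we find the recurrence by the entropy method of Beck and Spencer \cite{Be,Sp}.

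Our theorems do not cover general reciprocal numbers. They therefore leave open Lehmer's problem and the full conjecture of Boyd, and they do not reprove the bound of \cite{LM} for reciprocal dilatations.

\section{The Mahler measure}

The Mahler measure is multiplicative, and $M(R)\geq1$ for every nonzero integer Laurent polynomial $R$. In one variable, Jensen's formula says that $M(P)$ is the modulus of the leading coefficient times the product of the moduli of the roots outside the unit circle.

The following lemma is the only place where we use a bound on $M(P,Q)$.

\begin{lemma}\label{L:hardy}
Let $P,Q\in\Z[x]$ be nonzero, of degree at most $n$, with no common root, and with $M(P,Q)\leq B$. There are real sequences $(u_k)$ and $(v_k)$, vanishing for $k<0$, with the following properties.
\begin{enumerate}
\item The numbers $w_k=u_k^2+v_k^2$ satisfy $\sum w_k=1$ and $\sum kw_k\leq2n$.
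\item Let $u=\sum u_kx^k$ and $v=\sum v_kx^k$. If $F,G\in\Z[x^{\pm1}]$ and every coefficient of $Gu-Fv$ has absolute value at most $1/(2B)$, then $GP=FQ$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the unit circle, $|P|^2+|Q|^2$ is a positive, even trigonometric polynomial of degree at most $n$. By the Fej\'er--Riesz theorem it equals $|D|^2$, where $D$ is a real polynomial of degree at most $n$ with $D(0)>0$ and with no zeros in the closed unit disk. By Jensen's formula,
\[ D(0)=M(D)\leq\sqrt2\,B. \]
Let $u$ and $v$ be the Taylor series of $P/D$ and $Q/D$.

We have $|u|^2+|v|^2=1$ on the circle, so $\sum w_k=1$. The function $u$ maps the unit disk into the closed unit disk. It is either constant or at most $n$-to-one. Hence
\[ \pi\sum ku_k^2=\int_{|x|<1}|u'|^2\leq\pi n. \]
The same holds for $v$, and this proves (1).

For (2), suppose that $GP-FQ\neq0$. Its lowest coefficient is a nonzero integer. So the lowest coefficient of $Gu-Fv=(GP-FQ)/D$ has absolute value at least $1/D(0)>1/(2B)$.
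\end{proof}

\section{Boxes and entropy}

We will regard the sequence $w$ from Lemma~\ref{L:hardy} as a probability measure on $\Z$. It may be spread over a great many integers. The next lemma finds a bounded set $X$ outside of which $w$ is diffuse, in the sense that no translate of a much larger set $\Omega$ picks up much additional mass.

Given integers $s_1,\dots,s_e$ and $l\geq1$, define the \emph{box}
\[ X(l)=\{c_1s_1+\dots+c_es_e\mid c_i\in\Z,\ |c_i|\leq l\}. \]
When $e=0$ this is $\{0\}$. We do not assume that the sums are distinct.

\begin{lemma}\label{L:box}
Given $d\geq2$, there is an integer $K$ with $\log K\leq cd\log d$ for which the following holds. Let $w$ be a probability measure on the nonnegative integers with mean at most $m$. Then there are integers $s_1,\dots,s_e\in[0,dm]$, with $e<d$, and boxes $X,\Omega\subset X(K)$ so that
\begin{enumerate}
\item $|\Omega+X|\leq\frac43|\Omega|$, and
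\item $w(k-\Omega)\leq1/d$ for every integer $k\notin\Omega+X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose an integer $T\leq cd^2$ with $(4/3)^{T-1}>(2T+1)^d$. We add generators one at a time, starting with $e=0$. When there are $e$ generators, we set $l=(2T)^e$ and $X=X(l)$. We will maintain the condition that $w(X)>e/d$ if $e>0$. This forces $e<d$.

The box $X(Tl)$ is covered by $(2T+1)^e$ translates of $X$, so
\[ |X(Tl)|<(4/3)^{T-1}|X(l)|. \]
Hence there is an integer $t$ with $1\leq t<T$ and $|X((t+1)l)|\leq\frac43|X(tl)|$. Set $\Omega=X(tl)$. Since $\Omega+X=X((t+1)l)$, statement (1) holds. If (2) also holds, we stop.

Otherwise, there is a $k\notin\Omega+X$ with $w(k-\Omega)>1/d$. By Markov's inequality, the integers greater than $dm$ have total mass at most $1/d$. So $k-\Omega$ contains an integer $s_{e+1}\in[0,dm]$, which we add as a generator. We have
\[ k-\Omega\subset s_{e+1}+\Omega-\Omega. \]
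Therefore the new box, which has parameter $2Tl$, contains both $X$ and $k-\Omega$. These two sets are disjoint because $k\notin\Omega+X$. So the new box has mass greater than $(e+1)/d$, as required.

The process stops with $e<d$, and we can take $K=(2T)^d$.
\end{proof}

We write $\Ent(Z)$ for the Shannon entropy of a random variable $Z$, using natural logarithms.

\begin{lemma}\label{L:entropy}
If $Z$ is an integer-valued random variable with $\E|Z|\leq\mu$, then
\[ \Ent(Z)\leq1+\log(1+2\mu)\qquad\text{and}\qquad\Ent(Z)\leq3\sqrt\mu. \]
\end{lemma}

\begin{proof}
We may assume that $\mu>0$. For $t>0$, we apply Gibbs' inequality to the distribution proportional to $e^{-t|z|}$ and obtain
\[ \Ent(Z)\leq t\mu+\log\sum_{z\in\Z}e^{-t|z|}=t\mu+\log\Big(1+\frac{2}{e^t-1}\Big)\leq t\mu+\log\Big(1+\frac2t\Big). \]
Take $t=1/\mu$ for the first bound and $t=1/\sqrt\mu$ for the second.
\end{proof}

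\section{Universal finiteness}

We now prove Theorem~\ref{T:universal}. We look for $F$ and $G$ supported on $\Omega$, which gives $2|\Omega|$ unknowns. There are infinitely many coefficients of $Gu-Fv$ to control. By Lemma~\ref{L:box}, however, at most $\frac43|\Omega|$ of them carry much information.

\begin{proof}[Proof of Theorem~\ref{T:universal}]
After rounding up, we may assume that $B$ is an integer. Dividing $P$ and $Q$ by a common factor in $\Z[x]$ does not increase $M(P,Q)$, so we may also assume that they have no common root. Set
\[ A=400B^2\qquad\text{and}\qquad d=31(4AB)^4. \]
Note that $d\leq cB^{12}$. Let $u$, $v$, and $w$ be as in Lemma~\ref{L:hardy}. Apply Lemma~\ref{L:box} to $w$, with $m=2n$, to obtain $s_1,\dots,s_e$ and the boxes $X$ and $\Omega$. Let $N=|\Omega|$.

Choose $2N$ integers $f_j,g_j$, for $j\in\Omega$, independently and uniformly from $[-A,A]$. For each $k\in\Z$, let
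\[ Y_k=\sum_{j\in\Omega}(g_ju_{k-j}-f_jv_{k-j}). \]
This is the coefficient of $x^k$ in $(\sum g_jx^j)u-(\sum f_jx^j)v$. Let $Z_k$ be the integer nearest to $2BY_k$, with ties broken by a fixed rule. If $Z_k\neq0$ then $2B|Y_k|\geq1/2$. It follows that in all cases
\[ |Z_k|\leq4B|Y_k|\qquad\text{and}\qquad|Z_k|\leq(4B|Y_k|)^8. \]

The variables $f_j$ and $g_j$ are independent, symmetric, and bounded by $A$. So their moments are dominated by those of a centered Gaussian of variance $A^2$, and we have
\[ \E Y_k^2\leq A^2\,w(k-\Omega)\qquad\text{and}\qquad\E Y_k^8\leq105A^8\,w(k-\Omega)^4. \]

We now bound the entropy of each $Z_k$. For any $k$ we have $\E|Z_k|\leq4AB$, and so by the first bound of Lemma~\ref{L:entropy},
\[ \Ent(Z_k)\leq1+\log(1+8AB). \]
We use this for the indices $k\in\Omega+X$, of which there are at most $\frac43N$. For $k\notin\Omega+X$ we have $w(k-\Omega)\leq1/d$. The second bound of Lemma~\ref{L:entropy} then gives
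\[ \Ent(Z_k)\leq3\sqrt{105}\,(4AB)^4\,w(k-\Omega)^2\leq d\cdot w(k-\Omega)^2\leq w(k-\Omega). \]
Since $\sum_kw(k-\Omega)=N$, these indices contribute at most $N$ in total.

The whole sequence $Z=(Z_k)_{k\in\Z}$ takes finitely many values, so it is determined by finitely many of its terms. By subadditivity of entropy,
\[ \Ent(Z)\leq\tfrac43N\big(1+\log(1+3200B^3)\big)+N\leq N(13.1+4\log B). \]
On the other hand, the choice of the $f_j$ and $g_j$ has entropy
\[ 2N\log(2A+1)\geq2N\log(800B^2)\geq N(13.3+4\log B). \]
Therefore two different choices give the same sequence $Z$.

Subtracting them, we obtain $f,g\in\Z[x^{\pm1}]$, not both zero, supported on $\Omega$, and with coefficients bounded by $2A$. Every coefficient of $gu-fv$ has absolute value at most $1/(2B)$. By Lemma~\ref{L:hardy} we have $gP=fQ$. In particular both $f$ and $g$ are nonzero, and $P/Q=f/g$.

Let $a=(s_1,\dots,s_e,0,\dots,0)\in\Z^d$, so that $0\leq a_i\leq2dn$. For each element of $\Omega$, choose one way of writing it as $\sum c_is_i$ with $|c_i|\leq K$. This expresses $f$ and $g$ as $F_a$ and $G_a$, where $F$ and $G$ have exponents in $[-K,K]^d$ and coefficients in $[-2A,2A]$. Let $\TT(B)$ be the set of all pairs of nonzero polynomials satisfying these bounds. It is finite and depends only on $B$. The lengths of its members are at most
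\[ 2A(2K+1)^d\leq\exp(cd^2\log d)\leq\exp(cB^{25}), \]
after enlarging $c$.
\end{proof}

\section{Counting numbers of small measure I}

\begin{proof}[Proof of Theorem~\ref{T:count}]
Let $\alpha\in\A_n(B)$ have minimal polynomial $P$, and let $Q=x^nP^*$. On the unit circle we have $|Q|=|P|$, so $M(P,Q)=M(\alpha)\leq B$. By Theorem~\ref{T:universal}, there are $(F,G)\in\TT(B)$ and $a\in\Z^d$, with $0\leq a_i\leq2dn$, so that
\[ G_aP=F_aQ\neq0. \]
Since $\alpha$ is non-reciprocal, $Q(\alpha)\neq0$. Hence $F_a(\alpha)=0$.

There are at most $|\TT(B)|(2dn+1)^d$ possibilities for $F_a$. Each has at most $C n$ nonzero roots, where $C$ depends only on $B$. So we may take
\[ P_B(n)=Cn\,|\TT(B)|\,(2dn+1)^d, \]
which has degree $d+1$.
\end{proof}

\section{Counting numbers of small measure II}

\begin{proof}[Proof of Theorem~\ref{T:count2}]
By Bertrand's postulate there is a prime $p$ with $d+1<p\leq2d+2$. For integers $0<a_1<\dots<a_d\leq n/2$, consider
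\[ P=x^n+x^{a_d}+\dots+x^{a_1}+p. \]
Since $p>d+1$, every root of $P$ lies outside the closed unit disk. It follows that $M(P)=p$ and that the roots are non-reciprocal. It also follows that each nonconstant monic factor of $P$ has constant term of modulus greater than $1$. As $p$ is prime, $P$ is irreducible. Thus distinct choices of the $a_i$ give distinct elements of $\A_n(2d+2)$.

Finally, a root $\xi$ satisfies $|\xi|^n\leq(d+p)|\xi|^{n/2}$, and so $|\xi|\leq(3d+2)^{2/n}$.
\end{proof}

\section{Two theorems about specializations}

For $a\in\Z^d$, let $\nu(a)$ be the least sup norm of a nonzero vector in
\[ a^\perp=\{b\in\Z^d\mid a\cdot b=0\}. \]
We set $\nu(a)=\infty$ if there is no such vector. If $F$ is fixed and $\nu(a)$ is large enough, then distinct monomials of $F$ have distinct specializations. In this case $F_a$ has the same nonzero coefficients as $F$.

The first theorem we need is due to Lawton \cite{La}.

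\begin{theorem}\label{T:lawton}
Let $F$ be a nonzero Laurent polynomial in $d$ variables. If $a_j\in\Z^d$ and $\nu(a_j)\to\infty$, then $M(F_{a_j})\to M(F)$.
\end{theorem}

The second was conjectured by Schinzel and proved by Bombieri and Zannier; see Zannier's appendix to \cite{Sch}, and also \cite{BMZ}.

\begin{theorem}\label{T:BZ}
Let $F$ and $G$ be integer Laurent polynomials in $d$ variables that are coprime over $\Q$. There is a constant $C$ so that, if $\nu(a)>C$, then every common root of $F_a$ and $G_a$ in $\C^*$ is a root of unity.
\end{theorem}

We record one standard consequence of each. The first is the usual descent on the number of variables.

\begin{lemma}\label{L:descent}
Let $F$ and $G$ be nonzero integer Laurent polynomials in $d$ variables. There is a finite set of pairs $(F',G')$ of integer Laurent polynomials with the following property. Whenever $F_aG_a\neq0$, there is a pair $(F',G')$ in the set and an integer vector $b$ so that
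\begin{enumerate}
\item $F'_b/G'_b=F_a/G_a$,
\item every common root of $F'_b$ and $G'_b$ in $\C^*$ is a root of unity, and
\item $F'_b$ has the same nonzero coefficients as $F'$.
\end{enumerate}
\end{lemma}

\begin{proof}
We induct on $d$, the case $d=0$ being trivial. The greatest common divisor of $F$ and $G$ has nonzero specialization at each $a$ under consideration. Dividing by it, we may assume that $F$ and $G$ are coprime. By Theorem~\ref{T:BZ}, the pair $(F,G)$ itself then works for all $a$ with $\nu(a)$ large enough.

Each remaining $a$ lies in one of finitely many subgroups $v^\perp\cong\Z^{d-1}$. Fix a basis for each of these subgroups. Writing $a$ in this basis expresses $F_a$ and $G_a$ as specializations of a fixed pair of polynomials in $d-1$ variables. We apply the inductive hypothesis to those pairs whose members are both nonzero.
\end{proof}

For the second consequence, call a subgroup $\Lambda\subset\Z^d$ \emph{primitive} if $\Z^d/\Lambda\cong\Z^r$ for some $r$, and call $r$ its \emph{corank}. The image of a Laurent polynomial $R$ in the group ring of $\Z^d/\Lambda$ is a Laurent polynomial $R_\Lambda$ in $r$ variables. Its measure does not depend on the choice of basis. With the convention $M(0)=0$, we have $M(R_a)=M(R_{a^\perp})$.

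We write $\Lambda_j\to\Lambda$ if the indicator functions converge pointwise. By a diagonal argument, every sequence of primitive subgroups has a convergent subsequence. The limit $\Lambda$ is primitive. Being finitely generated, it is contained in $\Lambda_j$ for all large $j$. The next lemma is essentially due to Smyth \cite{Sm2}.

\begin{lemma}\label{L:limits}
Let $R$ be a Laurent polynomial in $d$ variables. If $\Lambda_j\to\Lambda$, then $M(R_{\Lambda_j})\to M(R_\Lambda)$. The set $V(R)$ of all the numbers $M(R_\Lambda)$ is compact, and its $(d+1)$st derived set is empty.
\end{lemma}

\begin{proof}
By Theorem~\ref{T:lawton}, we can choose $a_j$ orthogonal to $\Lambda_j$ so that
\[ |M(R_{a_j})-M(R_{\Lambda_j})|<1/j, \]
and so that $a_j\cdot v\neq0$ for each $v\notin\Lambda_j$ of norm at most $j$. For large $j$, the vector $a_j$ induces a vector $b_j$ on $\Z^d/\Lambda$, and $R_{a_j}=(R_\Lambda)_{b_j}$. Each fixed $v\notin\Lambda$ has $a_j\cdot v\neq0$ for all large $j$, and so $\nu(b_j)\to\infty$. The first statement now follows from Theorem~\ref{T:lawton}; it is trivial if $R_\Lambda=0$. The compactness of $V(R)$ follows from the first statement.

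Let $V_r$ be the set of numbers $M(R_\Lambda)$ with $\Lambda$ of corank at least $r$. If distinct primitive subgroups $\Lambda_j$ converge to $\Lambda$, then $\Lambda$ is properly contained in $\Lambda_j$ for large $j$, and hence has larger corank. So the derived set of $V_r$ is contained in $V_{r+1}$. Since $V_0=V(R)$ and $V_{d+1}$ is empty, we are done.
\end{proof}

\section{Minimal polynomials}

We write $\cont(F)$ for the greatest common divisor of the coefficients of $F$.

\begin{proof}[Proof of Theorem~\ref{T:minimal}]
Let $P$ be totally non-reciprocal, of degree $n$, with $M(P)\leq B$. Let $Q=x^nP^*$, so that $M(P,Q)=M(P)$. By Theorem~\ref{T:universal} and Lemma~\ref{L:descent}, we have $P/Q=F_b/G_b$, where $(F,G)$ lies in a finite set depending only on $B$, and where statements (2) and (3) of Lemma~\ref{L:descent} hold for $F$, $G$, and $b$.

Since $P$ and $Q$ are coprime in $\Q[x^{\pm1}]$, there is an $E'\in\Q[x^{\pm1}]$ with $F_b=PE'$ and $G_b=QE'$. By (2), every nonzero root of $E'$ is a root of unity. Thus $E'=qE$, where $E$ is cyclotomic and $q$ is a positive rational number. By Gauss's lemma and (3),
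\[ q=\cont(F)/\cont(P). \]
Set $R=F/q$. Then $R$ has integer coefficients and $R_b=PE$. As $1\leq\cont(P)\leq M(P)\leq B$, there are only finitely many possibilities for $R$.
\end{proof}

\section{Location of the measures}

\begin{proof}[Proof of Theorem~\ref{T:location}]
We first show that $\LL\subset\overline{\LL_1}$. Let $R$ be totally non-reciprocal, and choose $a_j$ with $\nu(a_j)\to\infty$. For large $j$, Theorem~\ref{T:BZ} says that the common nonzero roots of $R_{a_j}$ and $(R_{a_j})^*=(R^*)_{a_j}$ are roots of unity. Dividing $R_{a_j}$ by all of its cyclotomic factors therefore leaves a totally non-reciprocal polynomial with the same measure. So $M(R_{a_j})\in\LL_1$, and these numbers converge to $M(R)$ by Theorem~\ref{T:lawton}.

Next we show that $\overline{\LL_1}\subset\LL$. Suppose that $P_j\in\Z[x]$ are totally non-reciprocal and that $M(P_j)\to m$. We apply Theorem~\ref{T:minimal} and pass to a subsequence. This gives a single polynomial $R$ with
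\[ R_{a_j}=P_jE_j, \]
where each $E_j$ is cyclotomic. Passing to a further subsequence, we may assume that $a_j^\perp\to\Lambda$. We replace $R$ by $R_\Lambda$, and $a_j$ by the vector it induces on $\Z^d/\Lambda$. The displayed equation still holds, and now $\nu(a_j)\to\infty$. By Theorem~\ref{T:lawton}, $m=M(R)$.

Let $S$ be an irreducible integer polynomial, of content $1$, that divides both $R$ and $R^*$. Then $S_{a_j}$ divides both $P_jE_j$ and $P_j^*E_j^*$. Since $P_j$ and $P_j^*$ have no common nonzero root, every nonzero root of $S_{a_j}$ is a root of unity. For large $j$ the polynomial $S_{a_j}$ has content $1$, so it is cyclotomic and has measure $1$. By Theorem~\ref{T:lawton}, $M(S)=1$. Removing all such factors $S$ from $R$, with their full multiplicities, leaves a totally non-reciprocal polynomial of measure $m$. Thus $m\in\LL$, and we conclude that $\LL=\overline{\LL_1}$.

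Finally, by Theorem~\ref{T:minimal}, the set $\LL_1\cap[1,B+1]$ is contained in the union of the finitely many sets $V(R)$ with $R\in\RR(B+1)$. This union is compact by Lemma~\ref{L:limits}, and so it contains $\LL\cap[1,B]$. By the same lemma, one of its finite derived sets is empty.
\end{proof}

\medskip

\noindent{\em Remarks on the proof.}
\emph{(1)} Non-reciprocity is used only to produce a polynomial $Q$ that does not vanish at $\alpha$ and for which $M(P,Q)$ is bounded. Any other such $Q$ would serve. For example, taking $Q=1$ in Theorem~\ref{T:universal} shows that every nonzero integer polynomial $P$, reciprocal or not, with $\int_0^1\log^+|P(e^{2\pi it})|\,dt\leq\log B$ is a quotient of two integer Laurent polynomials of length at most $\exp(cB^{25})$. We do not know how to find a suitable $Q$ for a general reciprocal number of bounded measure.

\medskip

\noindent
\emph{(2)} The cyclotomic factor in Theorem~\ref{T:minimal} is necessary. The Arnoux--Yoccoz polynomials $x^g-x^{g-1}-\dots-x-1$ have measure less than $2$ and unbounded length. After multiplication by $x-1$, they become the specializations $x^{g+1}-2x^g+1$ of the single polynomial $x_1x_2-2x_2+1$.

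\begin{thebibliography}{BMZ}

\bibitem[Am]{Am} M. Amara, Ensembles ferm\'es de nombres alg\'ebriques, \emph{Ann. Sci. \'Ecole Norm. Sup.} 83 (1966).

\bibitem[AY]{AY} P. Arnoux and J.-C. Yoccoz, Construction de diff\'eomorphismes pseudo-Anosov, \emph{C. R. Acad. Sci. Paris} 292 (1981).

\bibitem[Be]{Be} J. Beck, Roth's estimate of the discrepancy of integer sequences is nearly sharp, \emph{Combinatorica} 1 (1981).

\bibitem[BMZ]{BMZ} E. Bombieri, D. Masser, and U. Zannier, Anomalous subvarieties---structure theorems and applications, \emph{Int. Math. Res. Not.} (2007).

\bibitem[Bo]{Bo} D. W. Boyd, Speculations concerning the range of Mahler's measure, \emph{Canad. Math. Bull.} 24 (1981).

\bibitem[Ca]{Ca} D. G. Cantor, Power series with integral coefficients, \emph{Bull. Amer. Math. Soc.} 69 (1963).

\bibitem[DS]{DS} H. T. Do and T. A. Schmidt, New infinite families of pseudo-Anosov maps with vanishing Sah--Arnoux--Fathi invariant, \emph{J. Mod. Dyn.} 10 (2016).

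\bibitem[DK]{DK} A. Dubickas and S. V. Konyagin, On the number of polynomials of bounded measure, \emph{Acta Arith.} 86 (1998).

\bibitem[FLM]{FLM} B. Farb, C. J. Leininger, and D. Margalit, Small dilatation pseudo-Anosov homeomorphisms and 3-manifolds, \emph{Adv. Math.} 228 (2011).

\bibitem[Fr]{Fr} D. Fried, Growth rate of surface homeomorphisms and flow equivalence, \emph{Ergodic Theory Dynam. Systems} 5 (1985).

\bibitem[La]{La} W. M. Lawton, A problem of Boyd concerning geometric means of polynomials, \emph{J. Number Theory} 16 (1983).

\bibitem[LM]{LM} C. J. Leininger and D. Margalit, On the number and location of short geodesics in moduli space, \emph{J. Topol.} 6 (2013).

\bibitem[Mc]{Mc} C. T. McMullen, Polynomial invariants for fibered 3-manifolds and Teichm\"uller geodesics for foliations, \emph{Ann. Sci. \'Ecole Norm. Sup.} 33 (2000).

\bibitem[Pi]{Pi} C. Pisot, La r\'epartition modulo 1 et les nombres alg\'ebriques, \emph{Ann. Scuola Norm. Sup. Pisa} 7 (1938).

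\bibitem[Sa]{Sa} R. Salem, A remarkable class of algebraic integers. Proof of a conjecture of Vijayaraghavan, \emph{Duke Math. J.} 11 (1944).

\bibitem[Sch]{Sch} A. Schinzel, \emph{Polynomials with special regard to reducibility}, with an appendix by U. Zannier, Cambridge University Press, 2000.

\bibitem[Sm1]{Sm1} C. J. Smyth, On the product of the conjugates outside the unit circle of an algebraic integer, \emph{Bull. London Math. Soc.} 3 (1971).

\bibitem[Sm2]{Sm2} C. J. Smyth, Closed sets of Mahler measures, \emph{Proc. Amer. Math. Soc.} 146 (2018).

\bibitem[Sp]{Sp} J. Spencer, Six standard deviations suffice, \emph{Trans. Amer. Math. Soc.} 289 (1985).

\bibitem[Th]{Th} W. P. Thurston, On the geometry and dynamics of diffeomorphisms of surfaces, \emph{Bull. Amer. Math. Soc.} 19 (1988).

\end{thebibliography}

\end{document}
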